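# Maximum weight independent set in even-hole-free graphs in polynomial time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that Maximum Weight Independent Set can be solved in polynomial time on even-hole-free graphs. The best previous algorithms ran in quasi-polynomial time. The algorithm follows from a structure theorem: every even-hole-free graph has a tree decomposition, computable in polynomial time, whose bags have bounded asteroidal number. We also obtain polynomial-time algorithms for counting independent sets and for Maximum Weight Induced Matching.

## 1. Introduction

A *hole* is an induced cycle of length at least four. Even-hole-free graphs can be recognized in polynomial time. Chang and Lu [3] achieved $O(n^{11})$, and Lai, Lu and Thorup [13] improved this to $O(n^9)$. A central motivation for studying the class is its resemblance to perfect graphs, on which Maximum Weight Independent Set (MWIS) is solvable in polynomial time. Whether the same holds for even-hole-free graphs has been a long-standing question, even without weights.

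Polynomial algorithms were known for even-hole-free graphs that have no cap [8], no pyramid [7], or bounded clique number [4]. The unweighted problem is fixed-parameter tractable in the solution size [12]. The strongest general result is due to Chudnovsky, Gartland, Hajebi, Lokshtanov and Spirkl [5]. They proved that even-hole-free graphs have tree decompositions whose bags have independence number $O(\log^{10} n)$. This gives quasi-polynomial algorithms for MWIS and Maximum Weight Induced Matching, and they asked for polynomial ones. The question for MWIS is still listed as open in July 2026 [17].

The bound of [5] cannot be made constant, because the layered wheels of Sintiari and Trotignon [14] require $\Omega(\log n)$. We therefore measure bags differently.

A vertex $x$ *separates* two vertices of $G$ if they lie in different components of $G-N[x]$. A stable (independent) set is *asteroidal* if none of its members separates two others. For $X\subseteq V(G)$, let $\operatorname{an}(X)$ be the largest size of a subset of $X$ that is asteroidal **in $G$**.

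**Theorem 1.** There is a constant $k_0$ such that every even-hole-free graph has a tree decomposition in which every bag $B$ satisfies $\operatorname{an}(B)\le k_0$. Such a decomposition can be computed in polynomial time.

Given a family $\mathcal H$ of nonempty connected vertex sets, a *packing* is a subfamily whose members are pairwise disjoint and have no edges between them.

**Theorem 2.** Given an even-hole-free graph and a list $\mathcal H$ of nonempty connected vertex sets with rational weights, one can find a maximum weight packing, and count all packings, in deterministic polynomial time. In particular, MWIS, Maximum Weight Induced Matching, and counting independent sets are solvable in polynomial time on even-hole-free graphs.

The exponent is a very large constant, which we have not tried to optimize.

**Outline and credits.** Section 3 derives Theorem 2 from Theorem 1. This extends the tractability of graphs of bounded asteroidal number, due to Broersma, Kloks, Kratsch and Müller [2]. Section 4 proves a separation property of wheels. It is a variant of the star cutset theorems of [1, 10], and we prove the exact form we need. Section 5 shows that a large asteroidal set in a neighborhood can be cut by one clique. Related analyses of attachments to pyramids appear in [5, 6].

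Section 6 turns this into balanced separators of bounded asteroidal number. Combining local separators with dominated balanced separators follows [4, 5], and flow–cut duality is also used in [5]. We avoid logarithmic losses by reducing to a covering program with two variables per covering constraint. Section 7 builds the decomposition, adapting the approach of [9] for independence number.

## 2. Preliminaries

Throughout, $G$ is even-hole-free. **All paths are induced.** We identify induced subgraphs with their vertex sets. For a path $P$, we write $P^\circ$ for its interior, $P[u,v]$ for a subpath, and $\ell(P)$ for its number of edges. Congruences are modulo 2. The empty set is a clique.

Two sets *touch* if they intersect or are joined by an edge, and are *anticomplete* otherwise. A vertex or set is *attached* to a set if it has a neighbor in it.

Subsets of asteroidal sets are asteroidal. Hence $\operatorname{an}$ is monotone and subadditive. It is at most 1 on cliques.

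A *theta* consists of two nonadjacent vertices, its *ends*, and three paths between them with pairwise anticomplete interiors. We use three elementary facts.

**(F1)** Every induced cycle is odd. Consequently there is no theta, the common neighbors of two nonadjacent vertices form a clique, and the union of two stable sets induces a forest.

**(F2)** Let $x\notin H$ have two nonadjacent neighbors on a hole $H$. The neighbors of $x$ cut $H$ into paths called *sectors*. Each sector forms an induced cycle with $x$, so it is odd. Hence $x$ has an odd number of neighbors on $H$.

**(F3)** Let $Y\subseteq N(x)$ be stable and let $P$ be a path in $G-N[x]$. Each vertex of $P$ has at most one neighbor in $Y$. Call it a *contact* if it has one. By (F1), consecutive contacts are at odd distance along $P$. So if $P$ has $j$ contacts, including both ends, then $\ell(P)\equiv j-1$. In particular, a path between nonadjacent neighbors of $x$ with interior in $G-N[x]$ is odd.

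We use three results from the literature.

**Theorem A** ([4, Theorem 1.4]). There is a constant $d$ such that, for every even-hole-free graph $G$ and probability measure $\mu$ on $V(G)$, there is a set $Y$ with $|Y|\le d$ for which every component of $G-N[Y]$ has measure at most $1/2$.

**Theorem B** ([11, 16]). A graph with no hole of length four has $O(n^2)$ maximal cliques, and they can be listed in polynomial time.

**Theorem C** ([15]). For any graph, one can compute in polynomial time a tree decomposition in which adjacent bags intersect in cliques and each bag induces a connected graph with no clique cutset.

## 3. The algorithm

*Proof of Theorem 2, assuming Theorem 1.* Root the tree decomposition. Order the vertices by nondecreasing depth of the topmost bag containing them. Let $G_v$ be induced by $v$ and all later vertices, and let $D_v$ be the component of $G_v$ containing $v$.

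Let $t$ be the topmost node containing $v$. Since $D_v$ is connected, all its vertices occur only in the subtree rooted at $t$. A vertex of $N(D_v)$ occurs in this subtree and precedes $v$, so it is in the bag at $t$. Thus $\operatorname{an}(N(D_v))\le k_0$.

For a connected set $R$ with first vertex $v$, compute the best packing inside $R$ by branching:

- If no chosen set contains $v$, recurse on the components of $R-v$.
- If $H\in\mathcal H$ is chosen, with $v\in H\subseteq R$, recurse on the components of $R-N[H]$.

Start with the components of $G$, and store every computed value. The cases partition the packings, so the same recursion counts them. It remains to bound the number of sets $R$ that arise.

By induction, each such $R$, with first vertex $v$, is a component of $G_v-N[\bigcup\mathcal I]$ for some packing $\mathcal I$ whose members each contain a vertex preceding $v$. Choose $\mathcal I$ minimal with this property. For each $H\in\mathcal I$, minimality gives a vertex $p_H\in G_v$ that is attached to $R$, lies in $N[H]$, and lies in no other $N[H']$ with $H'\in\mathcal I$.

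The connected set $H\cup\{p_H\}$ meets $D_v$ and is not contained in it. So $H$ contains a vertex $x_H\in N(D_v)$. The set
$$R\cup\bigcup_{H'\in\mathcal I,\ H'\ne H}\bigl(H'\cup\{p_{H'}\}\bigr)$$
is connected and avoids $N[x_H]$. Hence the vertices $x_H$ form an asteroidal set, and $|\mathcal I|\le k_0$. As $v$ and $\mathcal I$ determine $R$, at most $n(|\mathcal H|+1)^{k_0}$ sets arise.

For independent sets, take $\mathcal H$ to be the singletons. For induced matchings, take the edges. ∎

## 4. Wheels separate their sectors

**Lemma 3.** Let $x\notin H$ have three pairwise nonadjacent neighbors on a hole $H$. Then distinct components of $H-N(x)$ lie in distinct components of $G-N[x]$.

*Proof.* **Step 1: no vertex $r\notin H\cup N[x]$ is attached to two components of $H-N(x)$.**

Suppose $r$ is. By (F2), each of $x,r$ has an odd number of neighbors on $H$. Their common neighbors on $H$ form a clique $C$, so $|C|\le2$. Label every other neighbor of $x$ or $r$ on $H$ by $x$ or $r$, respectively.

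A *run* is a maximal sequence of equally labelled vertices along $H-C$, ignoring unlabelled vertices. A *gap* is the subpath from the last vertex of one run to the first vertex of the next. If $C=\emptyset$, we read cyclically, and there are at least four runs. Otherwise the runs are $B_1,\dots,B_t$ in order, and their labels include the pattern $r,x,r$.

We have the following parity rules.

(a) Two anticomplete gaps have opposite parity. A gap anticomplete to some vertex of $C$ is odd. In both cases, adding $x$ and $r$ gives a hole.

(b) If a run $B$ lies between gaps $\gamma,\gamma'$, then $\ell(\gamma)+\ell(\gamma')\equiv|B|$. Indeed, these gaps and the stretch between them form a sector of one of $x,r$, and the stretch consists of $|B|-1$ sectors of the other. Moreover, if $|B|$ is even, then $B$ is two adjacent vertices. This follows from (F2), applied to the hole formed with the enclosing sector.

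(c) If $C\neq\emptyset$ and $\gamma$ is the gap next to an end run $B$, then similarly $\ell(\gamma)\equiv|B|+1$.

*Suppose $C=\emptyset$ and there are four runs.* Each label has one even run and one odd run. The two even runs are consecutive, and by (b) the two gaps flanking this pair have equal parity. By (a) these gaps touch, so both odd runs are singletons. Then $x$ has exactly three neighbors on $H$, two of them adjacent, a contradiction.

*Suppose $C=\emptyset$ and there are at least six runs.* By (a) and (b), any three consecutive runs have odd total size, and two consecutive runs of equal parity are adjacent singletons. An even run would thus lie between two odd runs, giving an even total. So all runs are singletons and all gaps have length one, contradicting (b).

*Suppose $|C|=2$.* Since $t\ge3$, every gap is anticomplete to some vertex of $C$, and so is odd. Then all runs are even. But each label occurs an odd number of times.

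*Suppose $C=\{c\}$.* Each label occurs an even number of times. By (a), an even gap must be next to an end run consisting of a single neighbor of $c$.

- If there is no even gap, all runs are even. If $t\ge4$, the first and third gaps contradict (a). So $t=3$, and the neighbors of $x$ on $H$ are $c$ and an adjacent pair.
- If there is exactly one even gap, say the first, then $B_1$ and $B_2$ are the only odd runs. Each label then occurs an odd number of times.
- If there are two even gaps, they touch by (a). Either $t=3$ and $B_2$ is an adjacent pair, or $t=4$ and all runs are singletons. Again $x$ has exactly three neighbors on $H$, two of them adjacent.

Each outcome is a contradiction. This completes Step 1.

**Step 2: longer connections.**

Let $S$ be a sector of $x$ with $S^\circ\ne\emptyset$, and put $M=H-S^\circ$. Let $h_1,\dots,h_m$ be the neighbors of $x$ in order along $M$. Put
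$$O(S)=\{h_1,h_3,\dots,h_m\},\qquad T(S)=M-O(S).$$
Since $m$ is odd, these sets do not depend on the direction of $M$. The set $O(S)$ is stable.

If the lemma fails, then for some $S$ there is a path $R=r_1\dots r_k$ in $G-N[x]-H$ with $r_1$ attached to $S^\circ$ and $r=r_k$ attached to $T(S)$. Choose $S,R$ with $k$ minimum, and write $O,T$ for $O(S),T(S)$. Within $R$, only $r_1$ is attached to $S^\circ$, and only $r$ is attached to $T$.

*The neighbors of $r$ in $T$ lie in one sector.* If they all belong to $N(x)$, there is only one, by (F1). Otherwise $r$ is attached to the interior of a sector $S'\subseteq M$. By Step 1, $S'$ is unique and $k\ge2$. Reversing $M$ if necessary, let $S'=M[h_i,h_{i+1}]$ with $i$ odd.

Suppose $r$ is adjacent to $h_j$, with $j$ even and $j\neq i+1$. By minimality of $k$, we have $h_j\in O(S')$, so $j\ge i+3$. Thus $h_j$ is nonadjacent to $h_1,h_i,h_{i+1}$, and by (F1) so is $r$. If $r$ has just one neighbor $q$ on $S'$, there is a theta with ends $q,x$, through $h_i$, $h_{i+1}$ and $h_j$. Otherwise there is a theta with ends $r,x$: one path goes through $h_j$, one through $S'$ and $h_{i+1}$, and one through $R\cup S^\circ$ and $h_1$. This proves the assertion.

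So we may assume that the neighbors of $r$ in $T$ lie in $M[h_i,w]$, where $i$ is odd and $w=h_{i+1}$. Let $p$ and $q$ be the first and last of them. Put $g=h_{i+2}$ and $\pi(v)=\ell(M[h_1,v])$. Then $\pi$ is even on $O$ and odd at $w$.

Let $A$ be the set of members of $O$ attached to $R\cup S^\circ$. It contains $h_1$ and $h_m$. For $h\in A$, let $Q_h$ be a shortest path from $r$ to $h$ with interior in $R\cup S^\circ$, and put $\delta(h)=\ell(Q_h)$. This path follows $R$ backwards to the first neighbor of $h$. If there is none, it continues through $S^\circ$.

If $O$ is attached to $R$, let $h_0$ be the member of $O$ with a neighbor on $R$ closest to $r$.

**(1)** *If $h_0$ exists, then $\delta$ has constant parity on $A-h_0$.*

Let $h,h'\in A-h_0$ be distinct. Suppose first that neither is attached to $R$. Then they are $h_1$ and $h_m$. Start at $h_0$, step to its neighbor on $R$ closest to $r_1$, and follow $Q_h$ or $Q_{h'}$. Both resulting paths are odd by (F3), so $\delta(h)\equiv\delta(h')$.

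Otherwise we may assume that $h$ is attached to $Q_{h'}-h'$. Let $e_0$ and $e$ be the numbers of neighbors of $h_0$ and $h$ on this path. Applying (F3) to $\{h_0,h'\}$, $\{h_0,h,h'\}$ and $\{h,h'\}$ gives
$$\delta(h')-\delta(h_0)\equiv e_0,\qquad \delta(h')-\delta(h_0)\equiv e_0+e,\qquad \delta(h')-\delta(h)\equiv e.$$
Hence $\delta(h')\equiv\delta(h)$, proving (1).

Let $h^-$ be the last member of $A$ before $w$ on $M$, and $h^+$ the first after $w$. Both $Q_{h^-}\cup M[h^-,p]$ and $Q_{h^+}\cup M[q,h^+]$ induce cycles. Therefore:

**(2)** $\delta(h^-)\equiv\pi(p)$ and $\delta(h^+)\equiv\pi(q)$.

Applying (F3) to the path $Q_h\cup M[q,w]$ gives:

**(3)** *If $h\in A$ is not attached to $M[q,w]$, then $\delta(h)\not\equiv\pi(q)$.*

By (2) and (3), $h^+=g$, and $g$ is adjacent to $w$. The hypothesis on $x$ now gives $m\ge5$. Choose $h^*\in\{h_1,h_m\}-\{h_i,g\}$. By (3), $\delta(h^*)\not\equiv\delta(g)\equiv\pi(q)$.

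*Suppose $\pi(p)\equiv\pi(q)$.* By (2) and (3), $h^-=h_i$. One of $h_i,g$ is not an end of $M$, and so is attached to $R$. Thus $h_0$ exists. Since $\delta(h_i)\equiv\delta(g)\not\equiv\delta(h^*)$, (1) forces $h_0=h^*$. Then $Q_{h^*}$ forms an induced cycle with $M[h^*,p]$ if $h^*=h_1$, and with $M[q,h^*]$ if $h^*=h_m$. This gives $\delta(h^*)\equiv\pi(q)$, a contradiction.

*Suppose $\pi(p)\not\equiv\pi(q)$.* Then $p\ne w$. The walk from $h_i$ along $M$ to $p$, then to $r$ and along $Q_g$, has even length. By (F3) it has a chord, which must join $h_i$ to $Q_g-g$. Its end is not in $S^\circ$, since that would force $h_i=h_1$ and $g=h_m$. So $h_i$ has a neighbor on $R$ closer to $r$ than any neighbor of $g$. Hence $h_0$ exists, $h_0\ne g$, and $h^-=h_i$. Now both $\delta(h_i)$ and $\delta(h^*)$ differ in parity from $\delta(g)$, contradicting (1). ∎

## 5. Cutting an asteroidal set with a clique

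**Proposition 4.** Let $a$ be a vertex, let $D\subseteq G-N[a]$ be connected, and let $J\subseteq N(a)$ be an asteroidal set of 37 vertices, all attached to $D$. There is a clique $K\subseteq D$ such that every component of $D-K$ is anticomplete to at least two members of $J$.

Fix $a,D,J$ throughout this section. Call the members of $J$ *terminals*. A *route* is a path between two terminals with interior in $D$.

A *leg* for a route $W$ is a path $P=y\dots x$, disjoint from $W$, such that $y$ is a terminal, $P-y\subseteq D$, and $x$ is the only vertex of $P$ attached to $W$. We allow $x=y$.

**(R1)** *Each vertex of $D$ is adjacent to at most one terminal. Given two anticomplete connected subsets of $D$, at most one terminal is attached to both.*

Otherwise, together with $a$, we get a hole of length four or a theta.

**(R2)** *If $y\dots x$ is a leg for $W$ and $x$ is attached to $W^\circ$, then $x$ has exactly two neighbors on $W$, and they are adjacent.*

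Suppose $x\ne y$. A unique neighbor $q$ gives a theta with ends $q,a$, and two nonadjacent neighbors give a theta with ends $x,a$.

Suppose $x=y$. By (F2) for the hole $W\cup\{a\}$, the vertex $y$ has an even number of neighbors on $W$. If two of them are nonadjacent, Lemma 3 shows that $y$ separates the ends of $W$. This is impossible because $J$ is asteroidal.

### 5.1 Forks

A *fork* is a route $W=z\dots z'$ with a leg $P=y\dots x$ such that the neighbors of $x$ on $W$ are adjacent vertices $u,v\in W^\circ$. We take $u$ closer to $z$. The *halves* of the fork are $Q=W[z,u]-z$ and $Q'=W[v,z']-z'$.

**Lemma 5.** For any fork, a connected set $F\subseteq D-N[P]$ attached to $z$ or $z'$ touches at most one half.

*Proof.* Put $U=W[z,u]-u$ and $U'=W[v,z']-v$. Suppose $F$ touches both halves. Since $F$ avoids $u$ and $v$, some component of $F-W$ is attached to both halves and to $U\cup U'$. Replace $F$ by that component. We first observe:

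**(∗)** *A connected subset of $F$ attached to $U$ and to $v$ is attached to $U'$. Symmetrically, one attached to $U'$ and to $u$ is attached to $U$.*

Otherwise we get a route from $z$ to $z'$ on which $x$ has exactly one neighbor, contrary to (R2).

A *crossing* is a path $R=r_1\dots r_k$ in $F$ in which $r_1$ is the only vertex attached to $Q$, and $r_k$ is the only vertex attached to $Q'$. Crossings exist.

*Claim: no crossing is attached to $U\cup U'$.*

Suppose $R$ is. Define an index $s$, and a path $L$ from a neighbor of $z$ to $r_s$, as follows.

- If $r_1$ is attached to $Q-u$, let $s=1$. Let $L$ follow $Q$ from the neighbor of $z$ to the first neighbor of $r_1$, and then step to $r_1$.
- Otherwise, let $r_s$ be the first vertex of $R$ attached to $U\cup U'$. By (∗), it is adjacent to $z$. Let $L$ be the single vertex $r_s$.

Define $s'$ and $L'$ symmetrically, starting from $r_k$. Then $s\le s'$, and all neighbors of $z$ and $z'$ on $R$ lie in $R[r_s,r_{s'}]$.

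Let $p$ be the neighbor of $r_1$ on $Q$ closest to $u$, and let $q$ be the neighbor of $r_k$ on $Q'$ closest to $v$. The following sets induce paths in $D$:
$$\begin{aligned}
W_0&=L\cup R[r_s,r_{s'}]\cup L',\\
W_1&=L\cup R[r_s,r_k]\cup Q'[q,v]\cup(P-y),\\
W_2&=L'\cup R[r_1,r_{s'}]\cup Q[p,u]\cup(P-y).
\end{aligned}$$
Let $e$ and $e'$ be the numbers of neighbors of $z$ and $z'$ on $W_0$. Apply (F3) to these three paths with $\{z,z'\}$, $\{z,y\}$ and $\{z',y\}$, respectively. We get
$$\ell(W_0)\equiv e+e'-1,\qquad \ell(W_1)\equiv e,\qquad \ell(W_2)\equiv e'.$$
So the total length is odd.

Now let $C$ be the induced cycle $R\cup W[p,q]$. Every edge of $C$ except $uv$ lies in an odd number of the three paths. Every other edge lies in an even number of them, except that $ux$ and $vx$ each lie in one when $x\ne y$. So the total length is congruent to $\ell(C)-1$, which is even. This contradiction proves the claim.

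Take a crossing, and let $E$ be the component of $F-N(U\cup U')$ containing it. Then $E$ is attached to both $u$ and $v$. Some $f\in F$ is attached to both $E$ and $U\cup U'$. By (∗), $f$ is attached to both $U$ and $U'$. By the claim, $f$ is not attached to both halves. Say it is not attached to $Q'$, so it is adjacent to $z'$.

Take a path from $z$ to $v$ in $U\cup\{f\}\cup E\cup\{v\}$. It contains $f$, and together with $P$ it forms a route from $z$ to $y$. The neighbors of $z'$ on this route are $f$ and possibly $v$. As $f$ and $v$ are nonadjacent, this contradicts (R2). ∎

A fork is *rich* if $Q-u$ and $Q'-v$ are nonempty, and the components of $D-N[P]$ containing them are each attached to at least four terminals.

A *fan* consists of seven disjoint paths $P_i=z_i\dots t_i$ such that each $z_i$ is a terminal, each $Q_i=P_i-z_i$ is a nonempty subset of $D$, and the edges between different paths are exactly the edges $t_it_j$.

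**Lemma 6.** There is a rich fork or a fan.

*Proof.* Let $T\subseteq D$ be a minimal connected set to which all terminals are attached. Each non-cutvertex of $T$ is the only neighbor in $T$ of some terminal. Call these terminals *pendant*.

For a block $B$ and $w\in B$, the *branch at $w$* is the component containing $w$ after deleting the edges of $B$. Every branch in $T$ contains a non-cutvertex of $T$, and so leads to a pendant terminal. A three-vertex path $w_1w_2w_3$ within a block would therefore give a theta with ends $w_2,a$. So would a vertex $w_2$ lying in three blocks. Hence the blocks of $T$ are cliques, and each vertex lies in at most two of them.

Every path of $T$ thus extends to a route with pendant ends. By (R2), the neighbors in $T$ of a non-pendant terminal $y$ form a clique of size at least two. This clique is a whole block. Indeed, apply (R2) to a route through a neighbor of $y$ and any other vertex of the block.

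Consequently, in $T\cup J$ all blocks are cliques, each vertex of $T$ lies in exactly two blocks, and each terminal lies in exactly one. From now on, take blocks and branches in $T\cup J$. Every branch contains a terminal, and every block contains at most one. A block with at least eight vertices gives a fan, so assume there is none.

The blocks form a tree whose edges are the vertices of $T$. A centroid of this tree, weighted by terminals, is a block $B$ whose branches each contain at most 18 terminals. Since $37>2\cdot18$, we have $|B|\ge3$. Since $37>18+6\cdot3$, two branches, say at $u$ and $v$, each contain at least four terminals.

In each of these two branches, the vertices of $T-B$ form a connected set attached to all terminals of the branch. Take a route through $uv$ whose ends are nonadjacent to $u$ and $v$. Take a leg in a third branch. This is a rich fork. ∎

### 5.2 Proof of Proposition 4 when there is a rich fork

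Choose a rich fork with shortest leg $P=y\dots x$. Let $C,C'$ be the components of $D-N[P]$ containing $Q-u$ and $Q'-v$. By Lemma 5 they are distinct.

Let $R=u'\dots v'$ be any path in $D-C-C'$ in which $u'$ is the only vertex attached to $C$, and $v'$ is the only vertex attached to $C'$. We allow $u'=v'$. We claim that **$R$ is a single edge with both ends adjacent to $x$**.

By (R1), among the terminals attached to $C$, at most one is attached to each of
$$\{u'\},\qquad (R-u')\cup C',\qquad P-y.$$
So some terminal attached to $C$ is anticomplete to $R\cup C'\cup P$. Choose a terminal for $C'$ symmetrically. These two terminals are the ends of a route $W'$ passing through $C$, all of $R$, and $C'$.

Both $u'$ and $v'$ are attached to $P$. Let $x^*$ be the first vertex of $P$, starting from $y$, that is attached to $W'$. Then $P[y,x^*]$ is a leg for $W'$. By (R2), the neighbors of $x^*$ on $W'$ are two adjacent vertices of $R$. This gives a rich fork, so $x^*=x$ by minimality. Thus $u'$ and $v'$ are adjacent to $x$, and $x$ has exactly two neighbors on $R$, which are adjacent. The claim follows.

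Put $A=N(C)\cap D$ and $A'=N(C')\cap D$. By the claim:

- $A$ and $A'$ are disjoint;
- every edge between $A$ and $A'$ has both ends adjacent to $x$;
- any subset of $A\cup A'$ covering these edges disconnects $C$ from $C'$ in $D$.

The sets $N(w)\cap A'$, for $w\in A$, are nested. Otherwise there are $u_1,u_2\in A$ and $v_1,v_2\in A'$ with edges $u_1v_1,u_2v_2$ and nonedges $u_1v_2,u_2v_1$. Join $u_1,u_2$ by a path with interior in $C$, and join $v_1,v_2$ by a path with interior in $C'$. This gives a hole on which $x$ has exactly four neighbors, contrary to (F2).

Order $A$ as $u_1,u_2,\dots$ with nonincreasing neighborhoods in $A'$. If $A$ is a clique, put $K=A$. Otherwise, take the largest $j$ such that $\{u_1,\dots,u_j\}$ is a clique, and put
$$K=\{u_1,\dots,u_j\}\cup\bigl(N(u_{j+1})\cap A'\bigr).$$
Every vertex of the second part is adjacent to all of $u_1,\dots,u_{j+1}$, two of which are nonadjacent. So $K$ is a clique by (F1).

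In both cases $K$ covers all edges between $A$ and $A'$. Every component of $D-K$ is therefore anticomplete to $C$ or to $C'$. By (R1), it is anticomplete to at least three terminals. ∎

### 5.3 Proof of Proposition 4 when there is a fan

A *bypass* for $\{i,j\}$ is a route from $z_i$ to $z_j$ that is anticomplete to $P_l$ for some third index $l$.

Let $F$ be the interior of such a bypass. By (R1), $F$ touches $Q_i\cup Q_j$. Say it touches $Q_j$, and in this case write $i\to j$. For each $m\ne j,l$, apply Lemma 5 to the route $P_j\cup P_m$ with leg $P_l$. It follows that $F$ touches no $Q_m$ other than $Q_j$. Also, $F$ is not attached to $z_m$ for $m\ne i,j$, by (R1) applied to $F$ and $Q_i\cup Q_m$.

Suppose $i\to j$ and $i'\to j$ with $i\ne i'$, witnessed by $F$ and $F'$. There is a route from $z_i$ to $z_{i'}$ with interior in $F\cup F'\cup Q_j$. By (R1) its interior touches $Q_i\cup Q_{i'}$, so it contains $t_j$. For a fourth index $m$, the leg $P_m$ then contradicts (R2).

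So the digraph of arrows has in-degree at most one, and its underlying graph is 3-colorable. As there are seven indices, we may assume that no pair in $\{1,2,3\}$ has a bypass.

For $\{i,j,l\}=\{1,2,3\}$, let $K_i$ be the set of last vertices of legs starting at $z_i$ for the route $P_j\cup P_l$. Then $K_i\subseteq D$. Every route from $z_i$ to $z_j$ begins with such a leg, and hence meets $K_i$.

*Every $w\in K_i$ has exactly the neighbors $t_j,t_l$ on $P_j\cup P_l$.* Otherwise, by (R1) and (R2), its neighbors there lie in one path, say $P_j$, and include a vertex other than $t_j$. Its leg together with $P_j-t_j$ then contains a bypass for $\{i,j\}$.

*Any $w\in K_i$ and $w'\in K_j$ are distinct and adjacent.* Suppose not, and let $L,L'$ be their legs. If $L$ and $L'$ are anticomplete, then $L,L',P_l$ give a theta with ends $a,t_l$. Otherwise $L\cup L'$ contains a route from $z_i$ to $z_j$. By (R2) applied to $P_l$, this route contains neither $w$ nor $w'$. It is therefore a bypass, a contradiction.

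By (F1), at least two of $K_1,K_2,K_3$ are cliques. Their union $K$ is a clique meeting every route between two of $z_1,z_2,z_3$. So each component of $D-K$ is attached to at most one of these three terminals. With Lemma 6 and Section 5.2, this proves Proposition 4. ∎

## 6. Balanced separators

In this section, $G$ is connected and has no clique cutset. Hence $N(E)$ is not a clique for any component $E$ of any $G-N[x]$. All measures are rational.

**Lemma 7.** At most two members of an asteroidal set $J$ separate any given pair of vertices.

*Proof.* Assume $|J|\ge3$. Say that $x\in J$ *hides* $v$ if $v$ lies in a component $E_x$ of $G-N[x]$ other than the one containing $J-x$. A member separating a pair hides one of its vertices.

Suppose distinct $x,y\in J$ hide the same vertex. Then $E_x$ is anticomplete to $y$, so $E_x\subseteq E_y$. By symmetry, $E_x=E_y$. But then $N(E_x)\subseteq N(x)\cap N(y)$ is a clique, a contradiction. ∎

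Put $\Lambda=10^5$ and $c_0=2\Lambda$.

**Lemma 8.** Given a vertex $a$ and a probability measure $\mu$, one can find in polynomial time a set $X\not\ni a$ with $\operatorname{an}(X)\le c_0$ such that the following holds. If $\Gamma$ is the component of $G-X$ containing $a$, then every component of $\Gamma-N[a]$ has measure at most $1/2$.

*Proof.* We may assume that $G-N[a]$ has a component $D$ of measure greater than $1/2$, as otherwise $X=\emptyset$ works. We may also assume that, for every clique $K\subseteq D$, the graph $D-K$ has a component $D_K$ of measure greater than $1/2$. Otherwise a maximal clique of $D$ serves as $X$, and Theorem B lets us find it.

**The core.** A *pod* is a component of $D-K$ other than $D_K$, for some clique $K\subseteq D$. Each pod $E$ has measure less than $1/2$, and its neighborhood $N_D(E)$ in $D$ is a clique.

The union of two touching pods $E,E'$ is a pod. To see this, assume neither contains the other, and put $K=N_D(E)$ and $K'=N_D(E')$. Then $K$ meets $E'$, so $K\subseteq E'\cup K'$. Similarly $K'\subseteq E\cup K$. Thus $E\cup E'$ is a component of $D-(K\cap K')$. It is not $D_{K\cap K'}$, because it avoids the nonempty set $D_K\cap D_{K'}$.

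Let the *core* $D_0$ be the set of vertices of $D$ in no pod. The components of $D-D_0$ are exactly the maximal pods. The core is computable in polynomial time: a vertex $t\in D$ lies in a pod if and only if $t\notin D_{M-t}$ for some maximal clique $M$ of $D$.

A *link* is a pair $(z,t)\in N(a)\times D_0$ whose members are adjacent or are attached to a common maximal pod. Every path from $a$ to $D_0$ contains both members of a link. If $X\not\ni a$ meets every link, then $\Gamma$ avoids $D_0$. Each component of $\Gamma-N[a]$ then lies in a pod or outside $D$, so has measure less than $1/2$. It suffices to find such an $X$ with $\operatorname{an}(X)\le c_0$.

**Claim.** *There are no 37 links $(z_i,t_i)$ such that the $z_i$ are distinct and form an asteroidal set, and the $t_i$ are distinct and form a stable set.*

Otherwise Proposition 4 gives a clique $K$ such that two of the $z_i$, say $z_1$ and $z_2$, are anticomplete to $D_K$. If $K$ meets a maximal pod $E$, then $K\subseteq E\cup N_D(E)$, and replacing $K$ by $N_D(E)$ can only shrink $D_K$. So we may assume $K\subseteq D_0$.

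If $t_1\notin K$, then $t_1\in D_K$, since $t_1$ is in no pod. Every maximal pod attached to $t_1$ is then contained in $D_K$, so $z_1$ is attached to $D_K$, a contradiction. Thus $t_1\in K$, and likewise $t_2\in K$. They are therefore adjacent, which proves the claim.

**A linear program.** Let $\mathcal A$ be the family of asteroidal sets of size at most $2\Lambda+1$. Minimize $\lambda$ over vectors $\xi\in\mathbb R_{\ge0}^{V(G)}$ subject to
$$\xi_z+\xi_t\ge1\quad\text{for every link }(z,t),\qquad \sum_{v\in J}\xi_v\le\lambda\quad\text{for every }J\in\mathcal A.$$
This program has polynomial size. If its optimum is at most $\Lambda$, let $X$ consist of the members $v$ of links with $\xi_v\ge1/2$. Then $X$ avoids $a$, meets every link, and contains no asteroidal set of size $2\Lambda+1$, as required.

Suppose the optimum $\lambda$ exceeds $\Lambda$. By duality, there are a random link $(z,t)$ and a random $J\in\mathcal A$ such that
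$$\Pr[v\in\{z,t\}]\le\Pr[v\in J]/\lambda\qquad\text{for every vertex }v.$$
Draw 37 independent links $(z_i,t_i)$.

For $J,J'\in\mathcal A$, the union $J\cup J'$ induces a forest. So at most $|J|+|J'|\le4\Lambda+2$ pairs in $J\times J'$ are equal or adjacent. Hence, for $i\ne j$, the probability that $z_i,z_j$ are equal or adjacent is at most $(4\Lambda+2)/\lambda^2\le5/\Lambda$. The same bound holds for $t_i,t_j$.

For distinct $i,j,l$, condition on $z_j$ and $z_l$. By Lemma 7, the probability that $z_i$ separates them is at most $2/\Lambda$. The probability that any of these events occurs is at most
$$2\binom{37}{2}\frac5\Lambda+37\binom{36}{2}\frac2\Lambda=\frac{53280}{\Lambda}<1.$$
So some outcome contradicts the claim. ∎

Put $c=(6+3d)c_0+1$, with $d$ from Theorem A.

**Proposition 9.** Given a probability measure $\mu$, one can find in polynomial time a set $X$ with $\operatorname{an}(X)\le c$ such that every component of $G-X$ has measure at most $2/3$.

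*Proof.* For each vertex $a$, apply Lemma 8. At most two components of the resulting $\Gamma-N[a]$ have measure greater than $1/3$. Apply the lemma again with $\mu$ conditioned on each of them. Let $X_a$ be the union of the at most three sets obtained, and let $\Gamma_a$ be the component of $G-X_a$ containing $a$.

Then $\operatorname{an}(X_a)\le3c_0$, and every component of $\Gamma_a-N[a]$ has measure at most $1/3$. Put $Z=\{a:\mu(\Gamma_a)>1/2\}$.

*Case 1: there are distinct nonadjacent $a,b\in Z$ with $a\notin X_b$ and $b\notin X_a$.* Put
$$X=X_a\cup X_b\cup(N(a)\cap N(b)).$$
Then $\operatorname{an}(X)\le6c_0+1$. Suppose a component $\Gamma$ of $G-X$ has measure greater than $2/3$. It lies in $\Gamma_a\cap\Gamma_b$, so it meets both $N[a]$ and $N[b]$. Since $a,b\notin X$, it contains $a$ and $b$.

Let $A$ be the component of $\Gamma-N[b]$ containing $a$, and $B$ the component of $\Gamma-N[a]$ containing $b$. The sets $N[a]$ and $N[b]$ are disjoint within $\Gamma$. So a shortest path in $\Gamma$ from any vertex to their union avoids one of them. Hence $\Gamma=A\cup B$, and $\mu(\Gamma)\le2/3$, a contradiction.

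*Case 2: there is no such pair.* For an asteroidal set $J\subseteq Z$, counting pairs gives
$$\binom{|J|}{2}\le\sum_{a\in J}|X_a\cap J|\le3c_0|J|.$$
Thus $\operatorname{an}(Z)\le6c_0+1$.

By Theorem A applied to $G-Z$, there is a set $Y\subseteq V(G)-Z$ with $|Y|\le d$ such that every component of $G-Z-N[Y]$ has measure at most $1/2$. (If $\mu(Z)=1$, take $Y=\emptyset$.) Find $Y$ by exhaustive search, and put
$$X=Z\cup\bigcup_{y\in Y}X_y.$$
Then $\operatorname{an}(X)\le c$. A component of $G-X$ of measure greater than $2/3$ would meet $N[y]$ for some $y\in Y$, and so would lie in $\Gamma_y$. This contradicts $y\notin Z$. ∎

## 7. The tree decomposition

To stop separators from accumulating in the recursion, we need asteroidal number to be nearly additive across a separator.

**Lemma 10.** Let $G$ be connected with no clique cutset, and let $\operatorname{an}(X)\le c$. Let $J_1,J_2$ be asteroidal sets disjoint from $X$ such that no component of $G-X$ meets both. Then
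$$\operatorname{an}(J_1\cup J_2)\ge|J_1|+|J_2|-2c.$$

*Proof.* The set $J_1\cup J_2$ is stable. Call a member *inner* if it separates two other members. The remaining members form an asteroidal set. By symmetry, it suffices to show that $J_1$ has at most $c$ inner members. We may assume $|J_1|\ge2$.

For an inner $x\in J_1$, let $B_x$ be the component of $G-N[x]$ containing $J_1-x$. Some other component $E_x$ meets $J_2$. Since there is no theta, $N(E_x)\cap N(B_x)$ is a clique. Since $N(E_x)$ is not a clique, there is a vertex $w_x\in N(E_x)-N(B_x)$.

The set $F_x=E_x\cup\{w_x\}$ is anticomplete to $B_x$. The set $F_x\cup\{x\}$ is connected and meets both $J_1$ and $J_2$. So there is a vertex $u_x\in F_x\cap X$.

Let $y\in J_1-x$ be inner. Since $x\in B_y$, the connected set $F_y\cup\{y\}$ avoids $N[x]$. It therefore lies in $B_x$. Thus all $u_y$ with $y\ne x$ lie in the connected set $B_x$, which avoids $N[u_x]$. So the vertices $u_x$ are distinct and form an asteroidal subset of $X$. There are at most $c$ of them. ∎

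*Proof of Theorem 1.* First suppose $G$ is connected and has no clique cutset. Put $k=12c+3$. For a connected set $C$ with $\operatorname{an}(N(C))\le k$, we recursively build a tree decomposition of $G[N[C]]$ whose root bag contains $N(C)$. We start with $C=V(G)$.

Test by exhaustive search whether $N(C)$ contains an asteroidal set $J$ of size $k$. If it does not, put $X=\emptyset$. If it does, let $X$ be given by Proposition 9 for the uniform measure on $J$. Choose any $v\in C$, and take as root bag
$$B=N(C)\cup(X\cap C)\cup\{v\}.$$
Then $\operatorname{an}(B)\le k+c+1$.

We claim that every component $C'$ of $C-B$ satisfies $\operatorname{an}(N(C'))\le k$. If $J$ does not exist, this follows from $N(C')\subseteq N(C)\cup\{v\}$.

Otherwise, let $F$ be the component of $G-X$ containing $C'$. Let $J_1$ be a largest asteroidal subset of $N(C)\cap F$, and put $J_2=J-(F\cup X)$. Then $|J_2|\ge k/3-c$. Since $J_1\cup J_2\subseteq N(C)$, Lemma 10 gives
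$$|J_1|\le k+2c-|J_2|\le 2k/3+3c.$$
As $N(C')\subseteq(N(C)\cap F)\cup X\cup\{v\}$, we obtain
$$\operatorname{an}(N(C'))\le2k/3+4c+1=k.$$

Recurse on each $C'$, and join its root to $B$. Since $N(C')\subseteq B$, this gives a tree decomposition. Each call uses a different vertex $v$, so there are at most $n$ calls. The theorem holds in this case with $k_0=13c+4$.

For general $G$, apply Theorem C, and decompose each resulting bag $A$ as above. Every component of $G-A$ has a clique as its neighborhood. Hence every induced path of $G$ with both ends in $A$ stays in $A$. So a subset of $A$ that is asteroidal in $G$ is also asteroidal in $G[A]$, and the bound $k_0$ remains valid in $G$.

Every clique lies in some bag of any tree decomposition. We can therefore join the decompositions along the cliques given by Theorem C, without changing any bag. ∎
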